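\documentclass[a4paper]{amsart}
\usepackage[margin=3.5cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spin}{Spin}

\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Fbar}{\overline{F}}
\renewcommand{\theenumi}{\roman{enumi}}

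\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title[Separability and Behrend's conjecture]{Optimal cocharacters, separability and Behrend's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a connected reductive group in characteristic $p>0$. Behrend conjectured that the canonical reduction of a principal $G$-bundle on a curve has no infinitesimal deformations. We prove the conjecture whenever $p$ is not a torsion prime for the root system of $G$, and we show that for each torsion prime it fails on every curve of genus at least two. The same primes decide whether canonical reductions descend to imperfect ground fields. They also decide whether optimal destabilising cocharacters, for the action of a Levi subgroup on its weight spaces in the Lie algebra of $G$, can be chosen rationally.
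\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a connected reductive group over an algebraically closed field $k$ of characteristic $p>0$. An object which fails to be completely reducible, or to be semistable, typically determines a canonical parabolic subgroup of $G$ \cite{Kempf,Rousseau,Serre}. Uniqueness makes this subgroup descend along separable field extensions. Inseparable extensions are harder, since there one needs uniqueness to hold infinitesimally.

Gruchot, Litterick and R\"ohrle \cite{GLR}, following \cite{BMRT2011}, study complete reducibility relative to a reductive subgroup $K$ of $G$. They introduce a notion of separability for $K$, use optimal destabilising parabolic subgroups for the action of $K$ on $\fg=\Lie(G)$, and consider changes of the ground field. Here we combine these three themes, with $K$ a Levi subgroup, to settle a conjecture on the infinitesimal uniqueness of canonical parabolic subgroups.

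Let $X$ be a connected smooth projective curve over $k$. Behrend \cite{Behrend} showed that every principal $G$-bundle $E$ on $X$ has a \emph{canonical reduction} $E_P$ to a parabolic subgroup $P$. For $G=\GL_n$ this is the Harder--Narasimhan filtration; the general definition is recalled in Section~\ref{sec:notation}. Write $\fp=\Lie(P)$. The first-order deformations of $E_P$ inside $E$ are the sections of the associated vector bundle $E_P(\fg/\fp)$, and Behrend conjectured that there are none \cite[Conjecture 7.6]{Behrend}.

Our main result determines exactly when this is true. The \emph{torsion primes} of a root system \cite{Steinberg1975} are those of its irreducible components, which are as follows.
\[
\begin{array}{c|cccc}
\text{type} & A_n,\ C_n & B_n\ (n\ge3),\ D_n\ (n\ge4),\ G_2 & F_4,\ E_6,\ E_7 & E_8\\ \hline
\text{torsion primes} & \text{none} & 2 & 2,3 & 2,3,5
\end{array}
\]
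By a torsion prime for $G$ we always mean one for its root system; the fundamental group plays no role.

\begin{maintheorem}\label{THM:MAIN}
Let $G$ be a connected reductive group and $X$ a connected smooth projective curve over $k$.
\begin{enumerate}
\item If $p$ is not a torsion prime for $G$, then $H^0(X,E_P(\fg/\fp))=0$ for the canonical reduction $E_P$ of every $G$-bundle on $X$.
\item If $p$ is a torsion prime for $G$ and $X$ has genus at least $2$, then there is a $G$-bundle on $X$ whose canonical reduction satisfies $H^0(X,E_P(\fg/\fp))\ne0$.
\end{enumerate}
\end{maintheorem}

For large $p$ the conjecture follows from the semistability theorem for representations of low height \cite{IMP}, which grew out of Serre's work on complete reducibility. The best earlier results known to us are due to Heinloth \cite{Heinloth}. He treated the classical groups, proved the conjecture in types $G_2$, $F_4$, $E_6$, $E_7$, $E_8$ when $p$ exceeds $2$, $7$, $7$, $19$, $31$ respectively, and found a counterexample for $G_2$ in characteristic $2$. Theorem~\ref{THM:MAIN} decides all remaining cases. For $E_8$, for instance, the conjecture is true for $p\ge7$ and false for $p\le5$. Note that among the classical groups, the orthogonal groups in characteristic $2$ have to be excluded; Example~\ref{ex:SO8} verifies this directly for $\SO_8$.

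Behrend stated his conjecture for reductive group schemes over $X$, and our result holds in that generality.

\begin{maincorollary}\label{COR:SCHEMES}
Let $\cG$ be a reductive group scheme over $X$ with canonical parabolic subgroup $\cP$. If $p$ is not a torsion prime for the geometric fibres of $\cG$, then $H^0(X,\Lie\cG/\Lie\cP)=0$.
\end{maincorollary}

Theorem~\ref{THM:MAIN} rests on a rationality theorem in the relative setting. Let $L$ be a Levi subgroup of $G$. For a non-trivial character $\chi$ of $Z(L)^\circ$, let $\fg_\chi$ be the corresponding weight space. A non-zero vector in $\fg_\chi$ is unstable for the action of $L$. So it spans a subalgebra which is not relatively $G$-completely reducible with respect to $L$, and it has optimal destabilising cocharacters in $L$, cf.\ \cite[\S6]{GLR}.

\begin{maintheorem}\label{THM:OPTIMAL}
The following are equivalent.
\begin{enumerate}
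\item The characteristic $p$ is not a torsion prime for $G$.
\item For every field extension $F/k$ and all $L$ and $\chi$ as above, each non-zero $v\in\fg_\chi\otimes F$ has an optimal cocharacter in $L$ which is defined over $F$.
\end{enumerate}
\end{maintheorem}

The motivation for Behrend's conjecture was the descent of canonical reductions to imperfect fields. This question has the same answer.

\begin{maintheorem}\label{THM:FIELD}
\leavevmode
\begin{enumerate}
\item Let $\cG$ be a reductive group scheme over a geometrically connected smooth projective curve over a field $F$ of characteristic $p$. If $p$ is not a torsion prime for the geometric fibres of $\cG$, then the canonical parabolic subgroup of $\cG_{\Fbar}$ is defined over $F$.
\item If $p$ is a torsion prime for $G$ and $X$ has genus at least $2$, then there is a $G$-bundle on $X_{k(t)}$ whose canonical reduction is not defined over $k(t)$.
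\end{enumerate}
\end{maintheorem}

Several ingredients come from earlier work. The passage from a rational optimal parabolic subgroup to a degree inequality is the method of Ramanan and Ramanathan \cite{RR}. The link between separability and rationality appears in \cite{Hesselink,BP}, and McNinch \cite{McNinch} proved the rationality of optimal cocharacters for nilpotent elements under standard hypotheses in good characteristic. The point in Theorem~\ref{THM:MAIN}(i) is that only single vectors in the modules $\fg_\chi$ need to be controlled, so the heights of these modules are irrelevant. Our counterexamples use the direct images under Frobenius studied in \cite{Joshi,LP,Sun}, and they extend Heinloth's example for $G_2$.

The paper has the following structure. Section~\ref{sec:notation} collects background material. In Section~\ref{sec:separability} we use separability to find rational optimal cocharacters, and in Section~\ref{sec:torsion} we construct the counterexamples. Theorems~\ref{THM:MAIN} and \ref{THM:OPTIMAL} are proved in Section~\ref{sec:proof}. Section~\ref{sec:consequences} contains Corollary~\ref{COR:SCHEMES} and an application to vector bundles, and Section~\ref{sec:field} contains the proof of Theorem~\ref{THM:FIELD}.

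\section{Notation and preliminaries}\label{sec:notation}

We keep $k$, $p$, $G$ and $X$ as above. We write $g$ for the genus of $X$ and $\omega$ for its canonical bundle. The letter $K$ denotes a connected reductive group over $k$, with Lie algebra $\fk$, connected centre $Z_K$ and set of cocharacters $Y(K)$. Modules are rational and finite-dimensional. Simple roots are numbered as in Bourbaki.

For $\lambda\in Y(K)$ and a $K$-module $V$, let $V_\lambda(i)$ be the subspace on which $\lambda$ has weight $i$, and put $V_\lambda(\ge m)=\bigoplus_{i\ge m}V_\lambda(i)$. Let $P_\lambda=P_\lambda(K)$ be the parabolic subgroup with Lie algebra $\fk_\lambda(\ge0)$, and let $L_\lambda=C_K(\lambda)$ be its Levi subgroup. These subgroups also make sense for rational multiples of cocharacters.

The prime $p$ is \emph{very good} for a simple group if it is good and, in type $A_n$, does not divide $n+1$. A prime which is neither very good nor a torsion prime occurs only in type $A_n$, in type $C_n$ with $p=2$, and in type $G_2$ with $p=3$. Here $B_2$ is counted as $C_2$.

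\subsection{Optimal cocharacters}
Fix a maximal torus of $K$ and a positive definite integral form $(\ ,\ )$ on its cocharacter lattice, invariant under the Weyl group. By conjugation this gives a form for every maximal torus, and a length $|\lambda|$ for every $\lambda\in Y(K)$. For Levi subgroups of $G$ we use a form fixed for $G$.

For $0\ne v\in V$, let $m(v,\lambda)$ be the largest $m$ with $v\in V_\lambda(\ge m)$. The vector $v$ is \emph{unstable} if $m(v,\lambda)>0$ for some $\lambda$. In that case a non-zero $\lambda$ is \emph{optimal} for $v$ if it maximises $m(v,\lambda)/|\lambda|$. For vectors with coordinates in an extension field $F$ of $k$, these terms refer to the algebraic closure $\Fbar$.

\begin{definition}
A \emph{certificate} for $(\lambda,m)$, where $\lambda\ne0$, is a homogeneous polynomial $f$ of degree $d>0$ on $V_\lambda(\ge m)$ with the following properties. It factors through $V_\lambda(\ge m)/V_\lambda(\ge m+1)$. Moreover $f(hw)=\psi(h)f(w)$ for all $h\in P_\lambda$, where $\psi$ is a character of $P_\lambda$ such that, for some $c>0$,
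\[ \langle\psi,\nu\rangle=c\,(\lambda,\nu)\qquad\text{for all }\nu\in Y(T)\text{ and all maximal tori }T\le L_\lambda. \]
\end{definition}

\begin{theorem}\label{thm:kempf}
Let $v\in V$ be non-zero and unstable.
\begin{enumerate}
\item \textup{(\cite[Theorem 3.4, Corollary 3.5]{Kempf}, \cite{Rousseau}.)} Optimal cocharacters for $v$ exist, and they all define the same parabolic subgroup $P(v)$. Two of them of equal length are $P(v)$-conjugate. The stabiliser $C_K(v)$ is contained in $P(v)$.
\item \textup{(\cite[Proposition 1.12]{RR}.)} If $\lambda$ is optimal for $v$ and $m=m(v,\lambda)$, then there is a certificate $f$ for $(\lambda,m)$ with $f(v)\ne0$.
\end{enumerate}
\end{theorem}

Suppose that $\lambda$ is defined over $k$ and $v\in V\otimes\Fbar$. Then $f$ can be chosen over $k$, because the certificates with given $d$ and $\psi$ form a vector space defined over $k$. We also need the well-known converse of (ii), which goes back to Kirwan and Ness.

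\begin{lemma}\label{lem:converse}
Let $f$ be a certificate for $(\lambda,m)$, and let $w\in V_\lambda(\ge m)$ satisfy $f(w)\ne0$. Then $\lambda$ is optimal for $w$. It is also optimal for the component of $w$ in $V_\lambda(m)$.
\end{lemma}

\begin{proof}
We have $m(w,\lambda)=m$ and $dm=\langle\psi,\lambda\rangle=c|\lambda|^2$. Let $\nu\in Y(K)$, and choose a maximal torus $T$ of $K$ in $P_\lambda\cap P_\nu$. Conjugating $\lambda$ in $P_\lambda$ and $\nu$ in $P_\nu$ changes neither their lengths nor the filtrations of $V$, so we may assume that $\lambda,\nu\in Y(T)$.

Write $f$ in coordinates given by a basis of $T$-weight vectors. Some monomial of $f$ is non-zero at $w$. So $\psi=\chi_1+\dots+\chi_d$ on $T$, where $w$ has a non-zero component of each weight $\chi_j$. Hence
\[ d\,m(w,\nu)\le\langle\psi,\nu\rangle\le c\,|\lambda|\,|\nu|=d\,m\,|\nu|/|\lambda|. \]
This proves the first claim. The second follows, as $f$ takes the same value on $w$ and on its component in $V_\lambda(m)$.
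\end{proof}

\subsection{Principal bundles}
For a $K$-bundle $E$ on $X$ and a $K$-module $V$, let $E(V)$ be the associated vector bundle. For a character $\psi$, let $E(\psi)$ be the associated line bundle. The slope of a vector bundle $\cV$ is denoted by $\mu(\cV)$. There is a unique $\mu_E\in Y(Z_K)\otimes\mathbb{Q}$ with $\deg E(\psi)=\langle\psi,\mu_E\rangle$ for all characters $\psi$ of $K$. If $Z_K$ acts on $V$ by a character $\chi$, then $\mu(E(V))=\langle\chi,\mu_E\rangle$.

A character $\eta$ of a parabolic subgroup $Q$ of $K$ is \emph{dominant} if $\langle\eta,\alpha^\vee\rangle\ge0$ for all roots $\alpha$ of $Q$. The bundle $E$ is \emph{semistable} if $\deg E_Q(\eta)\le0$ for every reduction $E_Q$ to a parabolic subgroup and every dominant character $\eta$ of $Q$ which is trivial on $Z_K$.

For $\GL_n$ this is slope semistability, and trivial bundles are semistable. A bundle is semistable if and only if the induced bundles for the simple factors of the adjoint group are all semistable. This holds because the two groups have the same flag varieties and, up to positive multiples, the same characters $\eta$.

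\begin{theorem}[{\cite[Theorem 7.3]{Behrend}, see also \cite{BH}}]\label{thm:canonical}
Every $G$-bundle $E$ on $X$ has a reduction $E_P$ to a parabolic subgroup $P$, unique up to conjugating $P$, with the following properties.
\begin{enumerate}
\item The induced bundle $E_L$ for a Levi factor $L$ of $P$ is semistable.
\item $\deg E_L(\fg_\chi)>0$ for every weight $\chi$ of $Z_L$ on $\Lie R_u(P)$.
\end{enumerate}
\end{theorem}

This is the canonical reduction. Condition (ii) says that $P=P_{\mu_{E_L}}(G)$ and $L=C_G(\mu_{E_L})$. Theorem~\ref{thm:canonical} holds more generally for reductive group schemes over $X$, with parabolic subgroup schemes in place of reductions.

\section{Optimal cocharacters and separability}\label{sec:separability}

The following is the analogue for vectors of \cite[Definition 5.1]{GLR}.

\begin{definition}
A vector $v$ in a $K$-module is \emph{separable for $K$} if the Lie algebra of the reduced stabiliser $C_K(v)$ equals $\fk_v=\{x\in\fk : x\cdot v=0\}$.
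\end{definition}

If $v$ is separable for $K$ and $\lambda$ is optimal for $v$, then Theorem~\ref{thm:kempf}(i) gives $\fk_v\subseteq\Lie P_\lambda$. In particular
\begin{equation}\label{eq:S}
\fk_v\cap\fk_\lambda(i)=0\qquad\text{for all } i<0.
\end{equation}
It is this weaker property that matters.

\begin{definition}
A $K$-module $V$ has \emph{property} (S) if the following holds over every algebraically closed extension of $k$: whenever $\lambda$ is optimal for a vector $v\in V_\lambda(m)$, condition \eqref{eq:S} is satisfied.
\end{definition}

\begin{proposition}\label{prop:rational}
Suppose that $V$ has property \textup{(S)}, and let $F/k$ be a field extension. Then every non-zero unstable $v\in V\otimes F$ has an optimal cocharacter defined over $F$.
\end{proposition}

\begin{proof}
Choose $h_0\in K(\Fbar)$ such that $v_0=h_0^{-1}v$ has an optimal cocharacter $\lambda$ defined over $k$. Put $Q=P_\lambda$ and $m=m(v_0,\lambda)$. Let $f$ be a certificate for $(\lambda,m)$, defined over $k$, with $f(v_0)\ne0$. Consider the locally closed subscheme
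\[ \Sigma=\{\,hQ : h^{-1}v\in V_\lambda(\ge m),\ f(h^{-1}v)\ne0\,\} \]
of $(K/Q)_F$. The first condition defines the zero scheme of a section of the vector bundle on $(K/Q)_F$ associated with $V/V_\lambda(\ge m)$, and the second condition is open.

If $hQ\in \Sigma(\Fbar)$, then $\lambda$ is optimal for $h^{-1}v$ by Lemma~\ref{lem:converse}, and so $hQh^{-1}=P(v)$. Hence $h_0Q$ is the only point of $\Sigma_{\Fbar}$. Over $\Fbar$, the tangent space at this point is identified with
\[ \Bigl\{\,x\in\bigoplus_{i<0}\fk_\lambda(i) : x\cdot v_0\in V_\lambda(\ge m)\,\Bigr\}. \]
Suppose that $x$ is a non-zero element of this space. Let $x_i$ be its non-zero component of lowest degree, and let $w$ be the component of $v_0$ in $V_\lambda(m)$. The component of $x\cdot v_0$ of degree $m+i<m$ is $x_i\cdot w$, so $x_i\cdot w=0$. But $\lambda$ is optimal for $w$ by Lemma~\ref{lem:converse}, which contradicts (S).

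Thus $\Sigma_{\Fbar}$ is a single reduced point, and so $\Sigma=\Spec F$. The map $K(F)\to(K/Q)(F)$ is surjective \cite[20.5]{Borel}, so this point is $hQ$ with $h\in K(F)$. Then $h\lambda h^{-1}$ is optimal for $v$ and is defined over $F$.
\end{proof}

\begin{lemma}\label{lem:separable}
Suppose that $G$ is simple and $p$ is very good for $G$, or that $G=\GL_n$. Let $Z$ be a torus in $G$ and let $v\in\fg$ be a $Z$-weight vector. Then $v$ is separable for $C_G(Z)$.
\end{lemma}

\begin{proof}
The vector $v$ is separable for $G$. In very good characteristic this is a special case of \cite[Theorem 1.2]{BMRT2010}. For $\GL_n$ it holds because $C_G(v)$ is the unit group of the associative algebra $\fg_v$.

The torus $Z$ normalises $C_G(v)$, and taking fixed points of a torus commutes with forming the Lie algebra \cite[\S9]{Borel}. So $C_G(v)\cap C_G(Z)$ has Lie algebra $\fg_v\cap\Lie C_G(Z)$.
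\end{proof}

\begin{proposition}\label{prop:S}
Suppose that $p$ is not a torsion prime for $G$. Let $L$ be a Levi subgroup of $G$, and let $\chi$ be a non-zero weight of $Z_L$ on $\fg$. Then the $L$-module $\fg_\chi$ has property \textup{(S)}.
\end{proposition}

\begin{proof}
The hypothesis is preserved by extending $k$, so it suffices to work over $k$. Let $\lambda\in Y(L)$ be optimal for $v\in(\fg_\chi)_\lambda(m)$.

The roots in $\fg_\chi$ belong to a single simple factor $G_1$ of $G$. The character of a certificate is a sum of such roots, so Theorem~\ref{thm:kempf}(ii) shows that $\lambda$ is a cocharacter of $G_1$. The invariant form on a simple factor is unique up to a scalar, and \eqref{eq:S} only involves the action of root vectors on root vectors. Therefore the assertion depends only on the type of $G_1$, and we may replace $G$ by any reductive group with root system of that type.

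If $p$ is very good, or if the type is $A_{n-1}$ and we take $G=\GL_n$, then $v$ is separable for $L=C_G(Z_L)$ by Lemma~\ref{lem:separable}. So \eqref{eq:S} holds. Two cases remain.

\emph{Type $C_n$, with $p=2$.} Take $G=\Sp(W)$, with the form induced by the standard one for $\GL(W)$. Let $\widetilde L$ be the centraliser of $Z_L$ in $\GL(W)$. We claim that $\lambda$ is also optimal for $v$ with respect to $\widetilde L$. Given this, Lemma~\ref{lem:separable} yields \eqref{eq:S} for $\widetilde L$, and hence for $L$.

Let $\tilde\lambda\in Y(\widetilde L)$ be optimal for $v$. Let $\sigma$ be the involution of $\GL(W)$ sending an element to the inverse of its symplectic adjoint. It preserves $\widetilde L$ and lengths, and its differential fixes $v$. So $\sigma\circ\tilde\lambda$ is optimal too. By Theorem~\ref{thm:kempf}(i) it defines the same filtration of $W$ as $\tilde\lambda$, which means that
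\[ W_{\tilde\lambda}(\ge i)^\perp=W_{\tilde\lambda}(\ge 1-i)\qquad\text{for all } i. \]
Such a filtration is split by a symplectic basis, so it is defined by some $\nu\in Y(G)$. It is stable under $Z_L$, so $Z_L\le P_\nu(G)$. After conjugating $\nu$ in $P_\nu(G)$, we may assume that $\nu$ commutes with $Z_L$, that is, $\nu\in Y(L)$. Now $|\nu|=|\tilde\lambda|$ and $m(v,\nu)=m(v,\tilde\lambda)$. Thus the maximal ratio for $v$ is the same for $L$ and for $\widetilde L$, which proves the claim.

\emph{Type $G_2$, with $p=3$.} There is nothing to prove if $\lambda$ is central in $L$. Otherwise choose a maximal torus $T$ of $L$ with $\lambda\in Y(T)$. The roots of $L$ are $\pm\gamma$, where $\langle\gamma,\lambda\rangle>0$, and the negative part of $\fl=\Lie(L)$ is spanned by $e_{-\gamma}$.

The roots in $\fg_\chi$ form a $\gamma$-string, so they have distinct $\lambda$-weights. Hence $v$ is a multiple of a root vector $e_\delta$. By optimality $\lambda$ is a positive multiple of $\delta^\vee$, and so $\langle\delta,\gamma^\vee\rangle>0$. Let the string run from $\delta-q\gamma$ to $\delta+r\gamma$. Then $q-r>0$ and $q+r\le3$, so $r\le1$. In a Chevalley basis we therefore have $[e_{-\gamma},e_\delta]=\pm(r+1)e_{\delta-\gamma}\ne0$, as required.
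\end{proof}

\section{Counterexamples for torsion primes}\label{sec:torsion}

Throughout this section $g\ge2$, and $\Fr\colon X\to X$ is the absolute Frobenius morphism.

\subsection{Direct images under Frobenius}
Let $\cL$ be a line bundle of degree $d$. Then $\Fr_*\cL$ is a vector bundle of rank $p$, and the Riemann--Roch theorem gives
\begin{equation}\label{eq:slope}
\mu(\Fr_*\cL)=\frac{d+(p-1)(g-1)}{p}.
\end{equation}
The next estimate is known \cite{LP,Sun}; we include its short proof.

\begin{lemma}\label{lem:wronskian}
Every subsheaf $\cV\subseteq\Fr_*\cL$ of rank $r\ge1$ satisfies $p\,\mu(\cV)\le d+(r-1)(g-1)$. In particular $\Fr_*\cL$ is semistable.
\end{lemma}

\begin{proof}
Take a local coordinate $t$ and a local generator $e$ of $\cL$. To local sections $f_1e,\dots,f_re$ of $\cV$, assign the Wronskian
\[ \det\bigl(\mathrm{d}^{i}f_j/\mathrm{d}t^{i}\bigr)_{0\le i<r,\ 1\le j\le r}\; e^{r}(\mathrm{d}t)^{r(r-1)/2}. \]
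This is independent of $t$ and $e$, alternating, and linear with respect to $p$-th powers. So it defines a map $\Fr^*\det\cV\to\cL^r\otimes\omega^{r(r-1)/2}$. The map is non-zero, because elements of $k(X)$ which are linearly independent over the field of constants $k(X)^p$ have non-zero Wronskian. Comparing degrees gives the inequality, and \eqref{eq:slope} gives semistability.
\end{proof}

For a vector space or vector bundle $W$ of rank $p$, put
\[ R(W)=S^3W\quad(p=2),\qquad R(W)=S^2W\quad(p=3),\qquad R(W)=\Lambda^2W\quad(p=5). \]
In each case $R(k^p)$ is an irreducible $\GL_p$-module.

\begin{lemma}\label{lem:pair}
Let $p\in\{2,3,5\}$. There are semistable vector bundles $\cW$ of rank $p$ and $\cU$ of rank $p-1$ on $X$ such that $\mu(\cU)>\mu(R(\cW))$ and $\Hom(\cU,R(\cW))\ne0$.
\end{lemma}

\begin{proof}
Let $p=2$ and $\cW=\Fr_*\cO_X$. This bundle has degree $g-1$ and contains $\cO_X$. Let $\cU$ be the kernel of the adjunction map $\Fr^*\cW\to\cO_X$, which is surjective. It is a line bundle of degree $2(g-1)$. The rule $x\otimes y\mapsto xy^2$ defines an isomorphism $\cW\otimes\Fr^*\cW\to S^3\cW$. So $\cU=\cO_X\otimes\cU$ embeds in $S^3\cW$, which has slope $3(g-1)/2$.

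Now let $(p,j)$ be $(3,2)$ or $(5,3)$. Choose a line bundle $\cL$ with $\cL^2\otimes\omega^j\cong\omega$, and put $\cW=\Fr_*\cL$. By \eqref{eq:slope} we have $\mu(\cW)=(p-j)(g-1)/p$, and in both cases
\[ \mu(R(\cW))=2\mu(\cW)=\frac{p-1}{p}\,(g-1). \]
Let $\cU\cong(\Fr_*\cO_X)/\cO_X$ be the image of $\mathrm{d}\colon\Fr_*\cO_X\to\Fr_*\omega$. It has rank $p-1$ and slope $g-1$. By Lemma~\ref{lem:wronskian}, a subsheaf of $\Fr_*\omega$ of rank $r\le p-1$ has slope at most $(r+1)(g-1)/p\le g-1$. So $\cU$ is semistable (cf.\ \cite{Joshi}). It remains to embed $\Fr_*\omega$ in $R(\cW)$.

The bundle $\cW\otimes\cW$ is the direct image of $\cL\boxtimes\cL$ from the fibre product of $\Fr\colon X\to X$ with itself. Locally, the structure sheaf of this fibre product is $\cO_X[\delta]/(\delta^p)$, where $\delta=t\otimes1-1\otimes t$ generates the ideal of the diagonal. The powers of this ideal give a filtration
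\[ \cW\otimes\cW=I_0\supset I_1\supset\dots\supset I_p=0,\qquad I_i/I_{i+1}\cong\Fr_*(\cL^2\otimes\omega^i). \]
The involution which exchanges the two factors sends $\delta$ to $-\delta$, so it acts on $I_i/I_{i+1}$ as $(-1)^i$. Since $p$ is odd and $j+2\ge p$, its $(-1)^j$-eigensheaf in $I_j$ is isomorphic to $I_j/I_{j+1}\cong\Fr_*\omega$. Its $(-1)^j$-eigensheaf in $\cW\otimes\cW$ is $R(\cW)$, and the lemma follows.
\end{proof}

\subsection{From vector bundles to principal bundles}
We record slightly more than the failure of the conjecture, for use in Section~\ref{sec:field}.

\begin{definition}\label{def:witness}
A \emph{witness} for $G$ is a triple $(L,E_L,s)$ with the following properties.
\begin{enumerate}
\item $L$ is a Levi subgroup of $G$, and $E_L$ is a semistable $L$-bundle on $X$ with $C_G(\mu_{E_L})=L$.
\item $s$ is a non-zero section of $E_L(\fg_\chi)$, for some $\chi$ with $\langle\chi,\mu_{E_L}\rangle<0$.
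\item $s^{[p]}=0$ in the bundle of restricted Lie algebras $E_L(\fg)$.
\end{enumerate}
\end{definition}

Given a witness, put $P=P_{\mu_{E_L}}(G)$, and let $E_P$ and $E$ be the $P$-bundle and the $G$-bundle induced by $E_L$. By Theorem~\ref{thm:canonical}, $E_P$ is the canonical reduction of $E$. Since $\fg_\chi\cap\fp=0$, the section $s$ of $E(\fg)$ has non-zero image in $H^0(X,E_P(\fg/\fp))$.

\begin{lemma}\label{lem:levi}
Let $G$ be simple and adjoint, and let $\beta$ be a simple root with fundamental coweight $\lambda$. Put $L=L_\lambda$, and suppose that $\widetilde L$ is a product of general linear groups whose simple roots are identified with those of $L$. Let $\widetilde V$ be an irreducible $\widetilde L$-module of dimension $\dim\fg_\lambda(-1)$, whose highest weight $\xi$ satisfies $\langle\xi,\alpha^\vee\rangle=\langle-\beta,\alpha^\vee\rangle$ for all simple roots $\alpha$ of $L$.

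Then there is a homomorphism $\widetilde L\to L$ which induces an isomorphism of adjoint groups and under which $\fg_\lambda(-1)\cong\widetilde V$.
\end{lemma}

\begin{proof}
Let $\widetilde T\le\widetilde L$ and $T\le L$ be the maximal tori. The simple roots of $G$ form a basis of the character group of $T$. So there is a homomorphism $\widetilde T\to T$ which pulls back the simple roots of $L$ to those of $\widetilde L$, and $-\beta$ to $\xi$. By hypothesis it sends simple coroots to simple coroots. It is therefore compatible with the simply connected covering $[\widetilde L,\widetilde L]\to[L,L]$, and the two maps together define $\widetilde L\to L$.

The module $\fg_\lambda(-1)$ has highest weight $-\beta$, so it has $\widetilde V$ as a composition factor. The dimensions agree, so the two modules are isomorphic.
\end{proof}

\begin{proposition}\label{prop:witness}
If $p$ is a torsion prime for $G$ and $g\ge2$, then there is a witness for $G$.
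\end{proposition}

\begin{proof}
\emph{Step 1: the groups $G_2$, $F_4$ and $E_8$, for $p=2$, $3$ and $5$ respectively.} These groups are both adjoint and simply connected. Choose $\beta$ as in the table, let $\lambda$ be its fundamental coweight, and put $L=L_\lambda$.
\[
\begin{array}{c|c|c|c|c|c}
p & G & \beta & \text{type of } L & \dim\fg_\lambda(-1) & \dim\fg_\lambda(-p)\\ \hline
2 & G_2 & \alpha_2 & A_1 & 4 & 1\\
3 & F_4 & \alpha_2 & A_2A_1 & 12 & 2\\
5 & E_8 & \alpha_5 & A_4A_3 & 40 & 4
\end{array}
\]
On the factor of type $A_{p-1}$, the weight $-\beta$ restricts to $3\varpi_1$, $2\varpi_1$ and $\varpi_2$ respectively, for a suitable labelling. On the factor of type $A_{p-2}$, when there is one, it restricts to the fundamental weight of an end node. So Lemma~\ref{lem:levi} gives a homomorphism $\GL_p\times\GL_{p-1}\to L$ under which
\[ \fg_\lambda(-1)\cong\Hom(k^{p-1},R(k^p)). \]
Let $E_L$ be the $L$-bundle induced by the pair $(\cW,\cU)$ of Lemma~\ref{lem:pair}. It is semistable. The bundle $E_L(\fg_\lambda(-1))=\cU^*\otimes R(\cW)$ has negative slope and a non-zero section $s$. Thus $\mu_{E_L}$ is a positive multiple of $\lambda$, and conditions (i) and (ii) of Definition~\ref{def:witness} hold.

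Now $s^{[p]}$ is a section of $E_L(\fg_\lambda(-p))$. Up to a twist by a character, $\fg_\lambda(-p)$ is the natural module for $\GL_{p-1}$ or its dual. So $E_L(\fg_\lambda(-p))$ is semistable of negative slope, and $s^{[p]}=0$.

\emph{Step 2: the simply connected groups of types $B_3$ and $D_4$ for $p=2$, and $E_6$ for $p=3$.} Taking fixed points of groups of diagram automorphisms gives embeddings
\[ G_2\le\Spin_7\le\Spin_8,\qquad F_4\le E_6, \]
see \cite[\S8]{Steinberg1968}. Each simple root element of a subgroup is a product of simple root elements of the larger group, taken over an orbit of nodes. The root $\beta$ of Step 1 corresponds to the branch node of $D_4$ or $E_6$. So $\lambda$ is again a fundamental coweight of the larger group $G'$, and $L'=C_{G'}(\lambda)$ has type $A_1A_1$, $A_1A_1A_1$ or $A_1A_2A_2$.

The map from $L$ to each adjoint simple factor of $L'$ induces an isomorphism from an adjoint simple factor of $L$. Hence the $L'$-bundle $E_{L'}$ induced by $E_L$ is semistable. Moreover $\mu_{E_{L'}}=\mu_{E_L}$ is a positive multiple of $\lambda$. Therefore $(L',E_{L'},s)$ is a witness for $G'$.

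\emph{Step 3: the general case.} If $p$ is a torsion prime for $G$, then some Levi subgroup $M$ of $G$ has a simple factor of type $G_2$, $B_3$ or $D_4$ if $p=2$, of type $F_4$ or $E_6$ if $p=3$, and of type $E_8$ if $p=5$. Let $H$ be the simply connected cover of this factor. By Steps 1 and 2 there is a witness $(L_H,E_{L_H},s)$ for $H$. View $\mu=\mu_{E_{L_H}}$ as a rational cocharacter of $M$, and put $L=C_M(\mu)$.

Choose $\nu\in Y(Z_M)$ with $C_G(\nu)=M$, and a line bundle of degree $N$. Together with $E_{L_H}$, this line bundle induces an $L$-bundle $E_L$ via the product map $L_H\times\mathbb{G}_m\to L$ defined by $\nu$. Its adjoint factors are those of $E_{L_H}$ and trivial ones, so it is semistable. We have $\mu_{E_L}=\mu+N\nu$, and for large $N$ the centraliser of this in $G$ is $L$.

The map $\Lie(H)\to\fg$ is injective on sums of root spaces and respects the $p$-th power operation. Its image is centralised by $\nu$. So the image of $s$ satisfies (ii) and (iii) of Definition~\ref{def:witness}, and we obtain a witness for $G$.
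\end{proof}

\begin{example}\label{ex:SO8}
For $G=\SO_8$ and $p=2$ there is a particularly simple counterexample. Let $\cW=\Fr_*\cO_X$, and equip the rank $4$ bundle $\cV=\mathcal{E}nd(\cW)$ with the quadratic form $\det$. The adjoint factors of the resulting $\SO_4$-bundle are two copies of $\mathbb{P}(\cW)$, so this principal bundle is semistable.

Form the orthogonal bundle $\cW\oplus\cV\oplus\cW^*$, with the hyperbolic form on $\cW\oplus\cW^*$. The bundle $\cW$ is semistable of slope $(g-1)/2>0$, so the canonical reduction is given by the totally singular subbundle $\cW$. Hence $\cW^*\otimes\cV$ is a direct summand of $E_P(\fg/\fp)$. But $\cW$ is a sheaf of algebras, and multiplication defines a non-zero map $\cW\to\cV$.
\end{example}

\section{Proof of Theorems \ref{THM:MAIN} and \ref{THM:OPTIMAL}}\label{sec:proof}

The following form of the argument of \cite{RR} links the two theorems.

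\begin{proposition}\label{prop:vanishing}
Let $F=k(X)$, and let $V$ be a $K$-module on which $Z_K$ acts by a non-trivial character $\chi$. Suppose that every non-zero $v\in V\otimes F$ has an optimal cocharacter defined over $F$. If $E$ is a semistable $K$-bundle with $\deg E(V)<0$, then $H^0(X,E(V))=0$.
\end{proposition}

\begin{proof}
Note that all non-zero vectors are unstable, since $\chi$ is non-trivial. Suppose that $s$ is a non-zero section of $E(V)$. The bundle $E$ is trivial over $F$, by the theorems of Tsen and Steinberg \cite[8.6]{BS}. After choosing a trivialisation, $s$ becomes a vector $v\in V\otimes F$.

Every cocharacter defined over $F$ is $K(F)$-conjugate to one defined over $k$. So we can choose the trivialisation such that $v$ has an optimal cocharacter $\lambda$ defined over $k$. Put $Q=P_\lambda$ and $m=m(v,\lambda)$. Let $f$ be a certificate for $(\lambda,m)$, defined over $k$, with $f(v)\ne0$. Let $d$ be its degree and $\psi$ its character.

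The trivialisation defines a reduction of $E$ to $Q$ over $F$. Since $K/Q$ is projective, this extends to a reduction $E_Q$ over $X$. The section $s$ lies in the subbundle $E_Q(V_\lambda(\ge m))$, because it does so generically. Hence $f(s)$ is a non-zero section of $E_Q(\psi)$, and
\[ \deg E_Q(\psi)\ge0. \]

As $f$ is homogeneous of degree $d$, the restriction of $\psi$ to $Z_K$ is $d\chi$. So, with $n=\dim V$, the character $\eta=n\psi-d\det_V$ of $Q$ is trivial on $Z_K$. It is dominant, because $\langle\eta,\alpha^\vee\rangle=nc\,(\lambda,\alpha^\vee)\ge0$ for every root $\alpha$ of $Q$. Semistability of $E$ gives $\deg E_Q(\eta)\le0$, that is,
\[ n\deg E_Q(\psi)\le d\deg E(V)<0. \]
This is a contradiction.
\end{proof}

\begin{corollary}\label{cor:vanishing}
Suppose that $p$ is not a torsion prime for $G$. Let $L$ be a Levi subgroup of $G$ and let $E_L$ be a semistable $L$-bundle. If $\deg E_L(\fg_\chi)<0$, then $H^0(X,E_L(\fg_\chi))=0$.
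\end{corollary}

\begin{proof}
Combine Propositions~\ref{prop:S}, \ref{prop:rational} and \ref{prop:vanishing}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:MAIN}]
Let $E_P$ be the canonical reduction of a $G$-bundle, with Levi bundle $E_L$. The $P$-module $\fg/\fp$ has a filtration whose quotients are the modules $\fg_{-\chi}$, with trivial action of $R_u(P)$, where $\chi$ runs through the weights of $Z_L$ on $\Lie R_u(P)$. So $E_P(\fg/\fp)$ is filtered by the bundles $E_L(\fg_{-\chi})$.

By Theorem~\ref{thm:canonical}, $E_L$ is semistable and each $E_L(\fg_{-\chi})$ has negative degree. If $p$ is not a torsion prime, then none of these bundles has a non-zero section, by Corollary~\ref{cor:vanishing}. This proves (i).

Part (ii) follows from Proposition~\ref{prop:witness} and the discussion after Definition~\ref{def:witness}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:OPTIMAL}]
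Propositions~\ref{prop:S} and \ref{prop:rational} show that (i) implies (ii). Conversely, let $p$ be a torsion prime. Choose a curve $X$ of genus at least $2$ and a witness $(L,E_L,s)$ on it. The conclusion of Proposition~\ref{prop:vanishing} fails for the $L$-module $\fg_\chi$, so (ii) fails for $F=k(X)$.
\end{proof}

\section{Consequences of Theorem \ref{THM:MAIN}}\label{sec:consequences}

\begin{proof}[Proof of Corollary~\ref{COR:SCHEMES}]
Let $G$ be the adjoint group with the same root system as the fibres of $\cG$. The adjoint group scheme of $\cG$ is a form of $G$, and $G$ has only finitely many outer automorphisms. So there is a connected finite \'etale Galois covering $\pi\colon X'\to X$ over which this form is the automorphism group scheme of a $G$-bundle $E$.

The canonical parabolic subgroup of $\pi^*\cG$ is unique, so it descends to $X$. Semistability of its Levi quotient and positivity of the degrees descend as well. It is therefore $\pi^*\cP$. Parabolic subgroups of $\pi^*\cG$ correspond to parabolic reductions of $E$, and under this correspondence
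\[ \pi^*(\Lie\cG/\Lie\cP)\cong E_P(\fg/\fp). \]
The right-hand side has no non-zero sections by Theorem~\ref{THM:MAIN}(i). Pulling back sections along $\pi$ is injective, and the result follows.
\end{proof}

Corollary~\ref{cor:vanishing} also has consequences for vector bundles outside the range of the low height theorem. The $\GL_8$-module $\Lambda^3k^8$ has height $15$, so the following is not covered by \cite{IMP} for $p=7,11,13$.

\begin{corollary}
Let $p\ge7$ and let $\cW$ be a semistable vector bundle of rank $8$ on $X$. Then every line subbundle $\cL$ of $\Lambda^3\cW$ has degree at most $3\mu(\cW)$.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem:levi} with $G=E_8$, $\beta=\alpha_2$, $\widetilde L=\GL_8\times\GL_1$ and $\widetilde V=\Hom(k,\Lambda^3k^8)$, which has dimension $56$. The pair $(\cW,\cL)$ induces a semistable $L$-bundle $E_L$ with $E_L(\fg_\lambda(-1))=\cL^*\otimes\Lambda^3\cW$. This bundle has a non-zero section, so its degree is non-negative by Corollary~\ref{cor:vanishing}.
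\end{proof}

\section{Changing the field}\label{sec:field}

Canonical reductions are compatible with extensions of algebraically closed fields. Indeed, the scheme of reductions of a bundle to a given parabolic subgroup is locally of finite type, and degrees are locally constant on it. So a reduction which violates semistability over the larger field yields one over the smaller field.

\begin{proof}[Proof of Theorem~\ref{THM:FIELD}]
For (i) we follow Behrend's argument. The scheme of parabolic subgroups of $\cG$ is smooth and projective over the curve. Let $\cS$ be its scheme of sections, which is locally of finite type over $F$. The canonical parabolic subgroup $\cP$ of $\cG_{\Fbar}$ is a point of $\cS(\Fbar)$, with tangent space $H^0(\Lie\cG_{\Fbar}/\Lie\cP)$. This space is zero by Corollary~\ref{COR:SCHEMES}. So $\cS$ is \'etale over $F$ at this point, and $\cP$ is defined over the separable closure of $F$. By uniqueness $\cP$ is Galois-invariant, and hence it is defined over $F$.

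For (ii), take a witness $(L,E_L,s)$ for $G$. Let $E$ be the induced $G$-bundle and $E_P$ its canonical reduction. Let $\cS$ now be the scheme of sections of $E/P\to X$, and let $\sigma\in\cS(k)$ be the point given by $E_P$. Since $s^{[p]}=0$, the section $s$ of $E(\fg)$ is the differential of a homomorphism from $\alpha_p\times X$ to the automorphism group scheme of $E$ \cite[II, \S7, 3.5]{DG}. Thus $\alpha_p$ acts on $E$, and hence on $\cS$. The differential of the orbit map of $\sigma$ sends a generator of $\Lie\alpha_p$ to the image of $s$ in $T_\sigma\cS=H^0(X,E_P(\fg/\fp))$. This image is non-zero, so $\alpha_p$ does not fix $\sigma$.

Put $F=k(t)$ and $\cT=\Spec F(t^{1/p})$. This is an $\alpha_p$-torsor over $F$, where $\alpha_p$ acts by translating $t^{1/p}$. Twisting $E_F$ by $\cT$ gives a $G$-bundle $E'$ on $X_F$ with $E'_{\Fbar}\cong E_{\Fbar}$. Reductions of $E'$ to $P$ over $F$ correspond to $\alpha_p$-equivariant morphisms $\cT\to\cS_F$.

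Suppose that the canonical reduction of $E'_{\Fbar}$ is defined over $F$, and let $h\colon\cT\to\cS_F$ be the corresponding morphism. The composite of $h$ with $\Spec\Fbar\to\cT$ is the canonical reduction of $E_{\Fbar}$, which is $\sigma$. Since $\cT$ is the spectrum of a field, $h$ is the constant morphism with value $\sigma$. Equivariance of $h$ then says that $\alpha_p$ fixes $\sigma$ after the faithfully flat base change $\cT\to\Spec k$. Hence $\alpha_p$ fixes $\sigma$, a contradiction.
\end{proof}

\end{document}
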